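\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The Uniqueness Theorem for Toric Gravitational Instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Riemannian black hole uniqueness theorem under toric symmetry. A simply connected toric gravitational instanton of type ALE, ALF, or AF is either hyperk\"ahler or determined by its rod vectors and its geometry at infinity, up to scale in the ALE case. Moreover, every such instanton is given by a closed formula in the Hankel determinants of a positive measure. It follows that the only spin examples are hyperk\"ahler or Kerr, and that the only examples with a circle fibration at infinity are multi-Taub--NUT, Schwarzschild, and Taub-bolt. We also obtain new instantons with arbitrarily large signature. The proof rests on a finite dimensional variational principle for singular harmonic maps into the hyperbolic plane, which shows that the angle defects are the gradient of a convex function of the rod lengths.
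\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The black hole uniqueness theorems led to the conjecture \cite{Gibbons,Lapedes} that the Riemannian Kerr metrics are the only nonflat, asymptotically flat, Ricci flat 4-manifolds; see also \cite[Problem 116]{Yau}. Chen and Teo \cite{CT} found a counterexample with a 2-torus of isometries, and Li and Sun \cite{LS} found such examples with arbitrary second Betti number. What remains of the conjecture is the question of whether an instanton has hair. Is it determined by its topology and its geometry at infinity? We answer this question for toric instantons.

In either signature, the Einstein equations with two commuting symmetries reduce to a harmonic map into the hyperbolic plane with singularities along an axis. The map is determined by the type and location of its singularities \cite{KL,Weinstein}, but the resulting metric usually has conical singularities. The difficulty is to understand how the cone angles depend on these locations. In the Lorentzian setting Han, Khuri, Weinstein, and Xiong \cite{HKWX1} expressed the gradient of a renormalized energy through the angle defects, and proved the mass-angular momentum inequality by flowing downhill. They showed in \cite{HKWX2} that no configuration of several black holes is at rest. In the Riemannian setting rest points do exist. Those of \cite{LS} come from a fixed point theorem, which gives neither uniqueness nor a formula.

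We now describe the setting. Let $(r,\theta)$ be polar coordinates on the half-plane $\{(\rho,z)\mid\rho\geq0\}$, with $z=r\cos\theta$. For $c\geq 0$ and $N\in\R$, with $N=1$ if $c=0$, consider for large $r$ the model metric
\begin{equation}\label{model}
g_{c,N}=V\big(d\rho^2+dz^2+\rho^2(d\phi^1)^2\big)+V^{-1}(d\phi^2-N\cos\theta\,d\phi^1)^2,\qquad V=c+\frac Nr .
\end{equation}
Here $\phi\in\R^2/2\pi\Lambda$, and $\Lambda$ is any lattice in which $(1,\pm N)$ are primitive. Killing fields will be identified with vectors $v=(v^1,v^2)\in\R^2$. If $c=0$ the model is a cyclic quotient of $\R^4$ (type ALE). If $c>0$ and $N\neq0$ it is a quotient of a Taub--NUT end (type ALF). If $c>0$ and $N=0$ it is the quotient of $\R^4$ by a screw motion (type AF).

A \emph{toric instanton} is a complete, simply connected, Ricci flat 4-manifold $(M,g)$ with an effective isometric action of $\R^2/2\pi\Lambda$. We require that it be equivariantly diffeomorphic to a model outside a compact set, and that $|g-g_{c,N}|+R|\nabla(g-g_{c,N})|\to0$ as the distance $R$ tends to infinity.

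The orbit space is a half-plane. Its boundary is divided by the images $z_1<\dots<z_n$ of the fixed points, called \emph{nuts}, into \emph{rods} $\Gamma_0,\dots,\Gamma_n$. A primitive \emph{rod vector} $v_m\in\Lambda$ vanishes over $\Gamma_m$, and consecutive rod vectors form a basis of $\Lambda$. We fix their signs by
\begin{equation}\label{rod}
\det(v_{m-1},v_m)>0,\qquad v_n=(1,N),\qquad v_0=\pm(1,-N).
\end{equation}
The rod vectors are the topological data of the action. For $0<m<n$ we have $v_{m-1}+v_{m+1}=e_mv_m$, and up to orientation $e_m$ is the self-intersection of the sphere lying over $\Gamma_m$.

\begin{thm}\label{main}
Suppose that two toric instantons have the same model $(c,N,\Lambda)$ and the same rod vectors. Then either both are hyperk\"ahler Gibbons--Hawking manifolds, or they are equivariantly isometric, after a rescaling if $c=0$.
\end{thm}

Nothing is assumed about the rod lengths, or about the existence of a complex structure. In particular, each Li--Sun instanton is the only one with its rod vectors and model. The proof also produces the metric. Let $(r_k,\theta_k)$ be polar coordinates about $z_k$. Given an integer $d\geq0$ and weights $a_k>0$, set
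\begin{equation}\label{moments}
\mu_j=\sum_{k=1}^na_kz_k^je^{i\theta_k}-c\,\delta_{j,2d-1}+(\kappa+ic\rho)\delta_{j,2d},\qquad H_s=\det(\mu_{i+j})_{0\leq i,j<s},
\end{equation}
and $\bv=(H_d,H_{d+1})/H$. The constants $H>0$ and $\kappa\in\R$ are specified in Section \ref{sec3}. The associated \emph{determinant metric} is
\begin{equation}\label{metric}
g=\tau(d\rho^2+dz^2)+\tau^{-1}\big|\bv^2d\phi^1-\bv^1d\phi^2\big|^2,\qquad \tau=\rho^{-1}\im\big(\overline{\bv^1}\,\bv^2\big).
\end{equation}
For $d=0$ this is the Gibbons--Hawking ansatz \cite{GH} with potential $c+\sum a_k/r_k$.

\begin{thm}\label{explicit}
Every toric instanton is equivariantly isometric to a determinant metric.
\end{thm}

Some versions of the original conjecture now follow.

\begin{thm}\label{classical}
Let $M$ be a toric instanton which is not hyperk\"ahler.
\begin{enumerate}
\item For $0<m<n$ we have $|e_m|\leq1$ and $|v_m^1|<1$.
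\item If $M$ is spin, then it is a Riemannian Kerr manifold, possibly Schwarzschild.
\item If $c>0$ and $\pa_{\phi^2}$ generates a free circle action near infinity, then $M$ is Schwarzschild or Taub-bolt.
\item If $c=0$, then $\chi(M)$ exceeds the order of the fundamental group of the end.
\end{enumerate}
\end{thm}

The first statement has a partial converse.

\begin{thm}\label{existence}
Let $c>0$, and let $v_0,\dots,v_n$ satisfy \eqref{rod}, with consecutive vectors forming bases of $\Lambda$. Assume that $|e_m|\leq1$ and $0<|v_m^1|<1$ for $0<m<n$. Assume also that whenever $b-a\geq2$, some $v_m$ with $a<m<b$ is not an interior point of the convex hull of $\pm v_a,\pm v_b$. Then there is a toric instanton with these rod vectors. In particular, there are AF toric instantons whose signature is arbitrarily large in absolute value.
\end{thm}

The manifolds of \cite{LS} have signature at most one in absolute value, so this gives infinitely many further diffeomorphism types. An exact criterion for existence is stated after Theorem \ref{principle}, but it is not combinatorial. In particular, we do not decide whether every ALE toric instanton is hyperk\"ahler, as predicted in \cite{BKN}.

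To our knowledge, uniqueness without prescribed rod lengths was previously known only for Hermitian metrics \cite{AL,BG} and for a few small topologies \cite{AADNS}. Harmonic maps of degree at most one were described explicitly in \cite{LS}. Closed formulae of some kind are expected from integrability; see \cite{BZ,CT,KL} and the recent work \cite{ADN} on the Geroch conjecture for toric instantons. Determinant solutions of the underlying equation go back to the Atiyah--Ward ans\"atze \cite{AW}. What matters here is that the weights are positive and are selected by a maximum principle in finite dimensions. The bound $|v^1_m|<1$ is a Riemannian relative of the sign theorem in \cite{HKWX2}; compare also the angle comparison in \cite{LS}.

The idea of the proof is as follows. We introduce a set of matrices, called frames, which does not depend on the rod lengths. To each frame we attach candidate angle defects, and we maximize a function which is affine in the lengths and has these defects as its coefficients. The Euler--Lagrange equations force every maximizer to be a determinant metric. Uniqueness of harmonic maps then shows that a given instanton is a \emph{global} maximizer. If two instantons have the same rod vectors, each of them therefore solves the maximization problem of the other, and this forces their lengths to agree.

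Section \ref{sec2} recalls the reduction to harmonic maps. The variational principle is stated in Section \ref{sec3} and proved in Section \ref{sec4}. Section \ref{sec5} treats collisions of nuts, and the theorems above are proved in Section \ref{sec6}. The properties of determinant metrics are verified in Section \ref{sec7}, and one computation is left to the appendix.

\section{Background and Set Up}\label{sec2}

We use the standard reduction of toric instantons \cite{KL,LS,OR}. Let $G$ be the Gram matrix of the Killing fields. The function $\rho=\sqrt{\det G}$ is harmonic on the orbit space, and together with its conjugate it gives a global coordinate $w=z+i\rho$. The metric takes the form
\begin{equation}\label{weyl}
g=e^{2\nu}|dw|^2+\frac{\rho}{\im h}\,\big|h\,d\phi^1-d\phi^2\big|^2,
\end{equation}
where $h$ takes values in the upper half-plane $\mathbb H^2$. Write $\pa=\pa_w$, and let $\Delta=4\pa\bar\pa+\rho^{-1}\pa_\rho$ be the Laplacian of $\R^3$. Then $g$ is Ricci flat exactly when
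\begin{equation}\label{einstein}
\Delta h=\frac{8\,\pa h\,\bar\pa h}{h-\bar h},\qquad \pa(2\nu)=\frac{i}{4\rho}+i\rho\,\frac{\pa h\,\pa\bar h}{(\im h)^2}.
\end{equation}
The first equation says that $h$ is a harmonic map on the complement of the axis in $\R^3$. Set $z_0=-\infty$ and $z_{n+1}=\infty$. The map has the following two properties.
\begin{enumerate}
\item[(H1)] On compact subsets of $\{z_{m-1}<z<z_{m+1}\}$ we have
\[
G(v_{m-1},v_{m-1})\leq C(r_m+z-z_m),\qquad G(v_m,v_m)\leq C(r_m-z+z_m).
\]
\item[(H2)] The hyperbolic distance from $h$ to $h_{c,N}=Ne^{i\theta}+ic\rho$ tends to zero as $r\to\infty$.
\end{enumerate}
Property (H1) comes from the expansion of a smooth metric at an axis or a fixed point. For (H2), let $(\hat\rho,\hat z)$ be the coordinates of the model. The asymptotic condition gives $G=(1+o(1))G_{c,N}$ as quadratic forms, and $d\rho=d\hat\rho+o(|d\hat\rho|)$. Hence $\rho=(1+o(1))\hat\rho$ and $z=\hat z+o(r)$, and such a change of variables moves $h_{c,N}$ by a distance $o(1)$.

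The \emph{logarithmic angle defect} of $\Gamma_m$ is the constant
\[
b_m=\lim_{\rho\to0}\log\frac{\rho e^{\nu}}{G(v_m,v_m)^{1/2}}.
\]
It vanishes for a smooth metric. The following lemma is well known \cite{KL,LS,Weinstein}.

\begin{lem}\label{unique}
Given the nuts and the directions of the $v_m$, there is at most one solution of \eqref{einstein} satisfying \textup{(H1)}, \textup{(H2)}, and $b_n=0$.
\end{lem}

\begin{proof}
The product of the two right-hand sides in (H1) is a multiple of $\rho^2=\det G$. Thus (H1) places $h$ within locally bounded distance of a fixed diagonal map. The distance between two solutions is therefore bounded. It is subharmonic off the axis and tends to zero at infinity. Since the axis has zero capacity in $\R^3$, the distance vanishes. The function $\nu$ is then determined up to a constant, which is fixed by $b_n=0$.
\end{proof}

A \emph{rod structure} will mean any sequence $v=(v_0,\dots,v_n)$ in $\R^2$ satisfying \eqref{rod}, with $n\geq1$ and with no integrality condition. Its \emph{degree} $d$ is the number of times that the polygonal path $v_0v_1\cdots v_n$ crosses the vertical axis. The angles between consecutive vectors lie in $(0,\pi)$ and have sum $d\pi+2\arctan N$. Consequently $v_0=(-1)^d(1,-N)$ and $0\leq d\leq n$. Moreover $N>0$ if $d=0$, and $N<0$ if $d=n$. For fixed $n$, $d$, and $N$ the possible angles form a convex set.

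We will also use a reflection, given by $\phi^2\mapsto-\phi^2$ if $c>0$ and by exchanging $\phi^1$ and $\phi^2$ if $c=0$. It takes models to models. Once the signs in \eqref{rod} are restored, each angle is replaced by its supplement. Thus $e_m$ is replaced by $-e_m$, and $d$ is replaced by
\begin{equation}\label{dual}
d^*=n-d\quad\text{if }c>0,\qquad\qquad d^*=n-1-d\quad\text{if }c=0.
\end{equation}

\section{Frames and the Variational Principle}\label{sec3}

Fix $c\geq0$ and $0\leq d\leq n$, with $d<n$ if $c=0$. A \emph{frame} consists of a real $n\times(d+1)$ matrix $X=(E\ \,y)$ and a vector $\lambda\in\R^d$ such that
\begin{equation}\label{frame}
X^TX=\diag\big(I_d,\,N+|\lambda|^2\big),
\end{equation}
where $\lambda=0$ is required if $c=0$. For a diagonal $n\times n$ matrix $S$ set
\[
M(S)=X^TSX-\begin{pmatrix}0&\lambda\\ \lambda^T&0\end{pmatrix},\qquad A(S)=E^TSE.
\]
Let $S_m$ have its first $m$ diagonal entries equal to $1$ and the others equal to $-1$. Write $M_m=M(S_m)$, $A_m=A(S_m)$, and
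\[
\bv_m=(\det A_m,\ \det M_m),\qquad 0\leq m\leq n.
\]
Then $\bv_n=(1,N)$ and $\bv_0=(-1)^d(1,-N)$.

Each determinant metric has a frame. Let $l_1,\dots,l_d$ be an orthonormal basis of the polynomials in $x$ of degree less than $d$, with respect to the measure $\sum a_k\delta_{z_k}$. Let $\pi_d$ be the monic polynomial of degree $d$ orthogonal to them. Define
\begin{equation}\label{detframe}
E_{kj}=\sqrt{a_k}\,l_j(z_k),\qquad y_k=\sqrt{a_k}\,\pi_d(z_k),\qquad \lambda=c\eta,\qquad N=|y|^2-|\lambda|^2,
\end{equation}
where $\eta_j$ is the coefficient of $x^{d-1}$ in $l_j$. The constants in \eqref{moments} are chosen as follows. We take $H=\det(\sum a_kz_k^{i+j})_{0\leq i,j<d}$, and we let $\kappa$ be $2c$ times the coefficient of $x^{d-1}$ in $\pi_d$.

Let $\sigma$ be the linear functional with $\sigma(x^j)=\mu_j$, and let $U=\diag(e^{i\theta_k})$. In the basis $l_1,\dots,l_d,\pi_d$, the bilinear form $\sigma(QQ')$ has matrix
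\begin{equation}\label{matrix}
M(U)+ic\rho\,\diag(0,\dots,0,1).
\end{equation}
The two components of $\bv$ are the determinants of $A(U)$ and of this matrix. In particular $\bv=\bv_m$ on $\Gamma_m$. The next result is proved in Section \ref{sec7}.

\begin{prop}\label{detprop}
A determinant metric has the following properties.
\begin{enumerate}
\item It is Ricci flat and of the form \eqref{weyl}, with $h=H_{d+1}/H_d$ and $e^{2\nu}=\tau$.
\item For $1\leq m\leq n$,
\begin{equation}\label{Dm}
\det(\bv_{m-1},\bv_m)=\frac{2a_m}{H^2}\det\Big(\sum_ka_k|z_m-z_k|z_k^{i+j}+c\,\delta_{i+j,2d-2}\Big)_{0\leq i,j<d}^2>0.
\end{equation}
The metric extends smoothly over $\Gamma_{m-1}\cup\{z_m\}\cup\Gamma_m$ when $\bv_{m-1},\bv_m$ are taken as a basis of the lattice. In particular \textup{(H1)} holds with rod vectors $\bv_m$, and their angle defects vanish.
\item It is asymptotic to $g_{c,N}$ in the sense of Section \ref{sec1}, and \textup{(H2)} holds.
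\end{enumerate}
\end{prop}

Now let $v$ be a rod structure of degree $d$. Denote by $\cA(v)$ the set of frames such that
\[
\bv_m=t_mv_m\quad\text{with }t_m>0,\qquad 0<m<n.
\]
This set does not depend on the nuts. Given nuts with rod lengths $\ell_m=z_{m+1}-z_m$, define on $\cA(v)$ the function
\begin{equation}\label{F}
F_\ell=\sum_{m=1}^{n-1}\ell_m\log t_m-\frac2c|\lambda|^2,
\end{equation}
where the last term is omitted if $c=0$.

\begin{thm}\label{principle}
The set $\cA(v)$ is nonempty, and $F_\ell$ attains a maximum $\cF(\ell)$ on it. Up to the signs of the rows of $X$, every maximizer is the frame of a determinant metric with the given nuts. This metric is the solution described in Lemma \ref{unique}, and its angle defects are $b_m=\log t_m$. The function $\cF$ is convex and continuously differentiable on $(0,\infty)^{n-1}$, with $\pa\cF/\pa\ell_m=b_m$.
\end{thm}

Suppose that consecutive vectors of $v$ form bases of $\Lambda$. It follows that an instanton with rod vectors $v$ exists if and only if the convex function $\cF$ attains its infimum in the open orthant.

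\section{Maximizing Frames}\label{sec4}

We regard $\R^d$ as the subspace of $\R^{d+1}$ on which the last coordinate vanishes, and we extend $d\times d$ matrices by zeros. Let $M$ be a symmetric matrix of size $d+1$ with leading block $A$, and let $\psi$ be the last column of $\adj M$. For $l\in\R^d$ we have
\begin{equation}\label{alg}
\begin{gathered}
(\adj A)Ml=(\det A)\,l,\qquad \psi^TMl=0,\\
(\det A)\adj M-(\det M)\adj A=\psi\psi^T .
\end{gathered}
\end{equation}
The last identity is Jacobi's. The entries of $\psi$ are the maximal minors of the first $d$ columns of $M$. Hence $\det A=\det M=0$ if and only if $Ml=0$ for some nonzero $l\in\R^d$.

Let $X_k\in\R^{d+1}$ be the $k$th row of $X$, so that $M_k=M_{k-1}+2X_kX_k^T$. Determinants are affine under changes of rank one, and so \eqref{alg} gives
\begin{equation}\label{step}
\det(\bv_{k-1},\bv_k)=2(\psi_k\cdot X_k)^2,
\end{equation}
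where $\psi_k$ is the last column of $\adj M_k$. In particular $\psi_k\cdot X_k\neq0$ on $\cA(v)$.

Let $Z=\diag(z_1,\dots,z_n)$. A frame will be called \emph{stationary} for $Z$ if there is a $(d+1)\times d$ matrix $T$, with last row $\eta^T$, such that
\begin{equation}\label{stat}
ZE=XT,\qquad \lambda=c\eta.
\end{equation}
This definition makes sense even when some of the $z_k$ coincide.

\begin{lem}\label{lagrange}
The constraints \eqref{frame} and $\det(\bv_m,v_m)=0$ have independent differentials at each point of $\cA(v)$. Every critical point of $F_\ell$ on $\cA(v)$ is stationary for $Z$.
\end{lem}

\begin{proof}
Let $\epsilon\in\{0,1\}$, and suppose that at some point of $\cA(v)$ the form $\epsilon\,dF_\ell$ is a linear combination of the differentials of the constraints. Then there are covectors $\xi_m$ on $\R^2$ with $\xi_m(\bv_m)=\epsilon\ell_m$, and a symmetric matrix $\Theta$, such that
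\[
\sum_{m=1}^{n-1}\xi_m(\bv_m)-\operatorname{tr}\Big(\Theta\big(X^TX-\diag(I_d,N+|\lambda|^2)\big)\Big)-\frac{2\epsilon}c|\lambda|^2
\]
has vanishing differential in $(X,\lambda)$. Put $C_m=\xi_m^1\adj A_m+\xi_m^2\adj M_m$. Then $\xi_m(d\bv_m)=\operatorname{tr}(C_m\,dM_m)$, and \eqref{alg} gives
\begin{equation}\label{CM}
C_mM_ml=\epsilon\ell_m\,l,\qquad l\in\R^d.
\end{equation}
Define the symmetric matrices
\[
B_k=\tfrac12\Big(\Theta+\sum_{m<k}C_m-\sum_{m\geq k}C_m\Big),\qquad 1\leq k\leq n.
\]
Varying the row $X_k$ yields $B_kX_k=0$, and hence $B_kM_k=B_kM_{k-1}$. Since $B_{k+1}-B_k=C_k$, equation \eqref{CM} shows that
\[
B_{k+1}M_{k+1}l=B_{k+1}M_kl=B_kM_kl+\epsilon\ell_kl.
\]
Thus there is a linear map $T:\R^d\to\R^{d+1}$, independent of $k$, with
\begin{equation}\label{BM}
B_kM_kl=B_kM_{k-1}l=\epsilon z_kl-Tl.
\end{equation}
Taking the inner product with $X_k$ gives $\epsilon ZE=XT$.

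Next suppose that $c>0$, and write the last row of a symmetric matrix $B$ as $(B^\flat,B^\sharp)\in\R^d\times\R$. Varying $\lambda$ yields
\[
\sum_m C_m^\flat-\Theta^\sharp\lambda=-\frac{2\epsilon}c\lambda.
\]
We have $M_nl=(l,-\lambda\cdot l)$ and $M_0l=(-l,-\lambda\cdot l)$. Therefore the last components of \eqref{BM} for $k=n$ and $k=1$ read
\[
B_n^\flat-B_n^\sharp\lambda=-\eta,\qquad -B_1^\flat-B_1^\sharp\lambda=-\eta .
\]
Add these equations, and use $B_n-B_1=\sum C_m$ and $B_n+B_1=\Theta$. The result is $c\eta=\epsilon\lambda$, which holds trivially for $c=0$ as well. When $\epsilon=1$ we have obtained \eqref{stat}.

It remains to show that all multipliers vanish when $\epsilon=0$. In this case $XT=0$, so the first $d$ rows of $T$ vanish and $y\eta^T=0$. Also $\eta=0$, because either $c>0$ or $y\neq0$. By \eqref{BM}, the matrix $B_k$ annihilates the hyperplane $M_k\R^d=\psi_k^\perp$, and so it is a multiple of $\psi_k\psi_k^T$. Since $B_kX_k=0$ and $\psi_k\cdot X_k\neq0$, we find $B_k=0$. Hence $\Theta=0$ and $C_m=0$. Finally, $\xi_m$ is a multiple of $\det(\bv_m,\cdot)$, and by \eqref{alg} the matrix $C_m$ is the same multiple of $\psi_m\psi_m^T\neq0$. Thus $\xi_m=0$.
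\end{proof}

For a stationary frame let $L\subset\R^n$ be the image of $E$, and regard $\eta$ as a functional on $L$. Then \eqref{stat} reads $Zl=Jl+\eta(l)y$ for $l\in L$, where $J$ is the compression of $Z$ to $L$.

\begin{lem}\label{krylov}
For a stationary frame there is an orthogonal splitting $L=L_0\oplus L_1$, with $L_0$ invariant under $Z$ and $\eta|_{L_0}=0$. Moreover there is a vector $u\perp L_0$ such that, with $s=\dim L_1$, the vectors $u,Zu,\dots,Z^{s-1}u$ form a basis of $L_1$ and
\[
\eta(Z^ju)=\delta_{j,s-1}\quad(j<s),\qquad y-Z^su\in L_1 .
\]
If the $z_k$ are distinct and the frame lies in $\cA(v)$, then up to the signs of the rows it has the form \eqref{detframe}, with $a_k=u_k^2>0$.
\end{lem}

\begin{proof}
Let $L_0$ be the common kernel of the functionals $\eta J^j$, $j\geq0$. It is invariant under $J$, and $Z=J$ on it. Since $J$ is symmetric, the complement $L_1$ is also invariant under $J$. By the Cayley--Hamilton theorem, the functionals $\eta J^j$ with $j<s$ form a basis of $L_1^*$. If $s>0$, choose $u\in L_1$ with $\eta(J^ju)=\delta_{j,s-1}$ for $j<s$. Then $Z^ju=J^ju$ for $j<s$, these vectors are independent, and $Z^su=J^su+y$. If $s=0$, take $u=y$.

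Now let the $z_k$ be distinct. If $L_0\neq0$, then it contains a coordinate vector of $\R^n$, say the $k$th one, which we write as $El$. We then have $X_k=l$ and $\lambda\cdot l=0$, so $M_kl=X_k$. By \eqref{alg} this gives $\psi_k\cdot X_k=0$, which is impossible on $\cA(v)$. Hence $L_0=0$. Similarly $u_k=0$ would give $X_k=0$. Since $y\perp L$, it follows that $y=\pi_d(Z)u$.
\end{proof}

\begin{lem}\label{compact}
Fix $c$ and $N$. As $Z$ ranges over a compact set, the stationary frames form a compact set. If the $z_k$ are distinct, then $\bv_m\neq0$ for every stationary frame and every $m$.
\end{lem}

\begin{proof}
By \eqref{stat} we have $|y||\eta|\leq\|Z\|$. Together with $|y|^2-c^2|\eta|^2=N$, this bounds $y$, $\eta$, and $T$. If $\bv_m=0$, then $M_ml=0$ for some nonzero $l\in\R^d$. For $z\in\Gamma_m$ this leads to the contradiction
\[
0=l^TM_m(zl-Tl)=\sum_k|z-z_k|\,(El)_k^2+c\,(\eta\cdot l)^2>0. \qedhere
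\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{principle}]
On $\cA(v)$ we have $t_m\leq C(1+|\lambda|^2)$. Hence $F_\ell\to-\infty$ if $|\lambda|\to\infty$ or if some $t_m\to0$, locally uniformly in $\ell$. So a maximizer exists whenever $\cA(v)\neq\emptyset$, and it is stationary by Lemma \ref{lagrange}.

We next show that $\cA(v)\neq\emptyset$. This property depends only on the directions of the $v_m$, and for fixed $n$, $d$, $N$ these directions form a connected set. The property is open by the first part of Lemma \ref{lagrange}. It is closed by Lemma \ref{compact}, applied to maximizers for one fixed choice of nuts. It therefore suffices to give one example.

Take any frame of the form \eqref{detframe}. Multiplying all weights by $s>0$ changes $N$ to $s|y|^2-s^{-1}|\lambda|^2$. Here $y\neq0$ if $d<n$, and $\lambda\neq0$ if $c>0$ and $d>0$. Hence every value of $N$ allowed by Section \ref{sec2} is attained. By \eqref{Dm}, the vectors $\bv_m$ form a rod structure. To find its degree, interpolate linearly between consecutive $S_m$. Then $(\det A,\det M)$ traces the polygon, while $A$ increases from $-I$ to $I$. The polygon is transverse to the vertical axis, so exactly one eigenvalue of $A$ vanishes at each crossing, and the crossings are isolated. There are thus $d$ crossings, as required.

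By Lemma \ref{krylov} and Proposition \ref{detprop}, each maximizer gives a solution as in Lemma \ref{unique}. Its defects with respect to $v_m=\bv_m/t_m$ are $\log t_m$. All maximizers therefore have the same $t_m$. Finally, $\cF$ is a maximum of affine functions of $\ell$, taken locally over a compact set, and the maximizing slope is unique. Hence $\cF$ is convex and $C^1$, with gradient $(\log t_m)$.
\end{proof}

\section{Collision of Nuts}\label{sec5}

This section is needed only for Theorem \ref{existence}.

\begin{prop}\label{collision}
Let $v$ satisfy the hypotheses of Theorem \ref{existence}. Consider a frame in $\cA(v)$ which is stationary for $z_1\leq\dots\leq z_n$. Suppose that $t_m\geq1$ for all $m$, with equality whenever $z_m<z_{m+1}$. Then the $z_k$ are distinct.
\end{prop}

\begin{proof}
Set $t_0=t_n=1$. For $a<b$, let $W\subset\R^n$ be spanned by the coordinate vectors numbered $a+1,\dots,b$. We say that $[a,b]$ is \emph{collapsed} if there are subspaces $W_0\subset W_1\subset W$ with $\dim W_1=\dim W_0+1$, and vectors $\mathbf p,\mathbf q\in\R^2$, such that
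\begin{equation}\label{coll}
\pm\bv_m=\alpha_m\mathbf p+\beta_m\mathbf q,\qquad a\leq m\leq b.
\end{equation}
Here $\alpha_m$ and $\beta_m$ are the determinants of the compressions of $S_m$ to $W_0$ and $W_1$, so they lie in $[-1,1]$. The vectors $\mathbf p,\mathbf q$ are independent, because consecutive $\bv_m$ are. Also $\bv_a=\pm(\mathbf p-\mathbf q)$ and $\bv_b=\pm(\mathbf p+\mathbf q)$. It follows that $\bv_m$ lies in the convex hull of $\pm\bv_a,\pm\bv_b$, and that it lies on the boundary exactly when $|\alpha_m|=1$ or $|\beta_m|=1$.

\emph{Step 1. If $W$ is an eigenspace of $Z$, then $[a,b]$ is collapsed.} Apply Lemma \ref{krylov} and set $W_0=L_0\cap W$. The complement of $W_0$ in $L_0$ is orthogonal to $W$. The projections to $W$ of $y$ and of all vectors in $L_1$ are multiples of one unit vector $\hat u\perp W_0$. They are not all zero, since otherwise $\bv_a,\dots,\bv_b$ would be parallel. Put $W_1=W_0\oplus\R\hat u$. For $a\leq m\leq b$, the Schur complement of the $W_0$ block in $M_m$ has the form
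\[
M'+(\beta_m/\alpha_m)\,\zeta\zeta^T,
\]
with $M'$ and $\zeta$ independent of $m$. Taking determinants gives \eqref{coll} when $\alpha_m\neq0$. The general case follows by continuity in the diagonal matrix $S$.

\emph{Step 2. If $[a,b]$ is collapsed, $a<m<b$, and $\bv_m$ lies on the boundary of the hull, then $[a,m]$ and $[m,b]$ are collapsed.} Since $S_m$ is an orthogonal involution, its compressions to a subspace of $W$ and to the complement in $W$ have the same determinant up to sign, and this sign does not depend on the subspace. Replacing $W_0\subset W_1$ by $W_1^\perp\subset W_0^\perp$ if necessary, we may therefore assume that $|\alpha_m|=1$. Then $W_0$ is invariant under $S_m$, and so it splits between the coordinates up to $m$ and those after $m$. The computation of Step 1 now applies to each of these two groups of coordinates.

\emph{Step 3.} Suppose that some nuts coincide. By Step 1 there is a collapsed interval with $b-a\geq2$ and $t_a=t_b=1$. Choose a shortest such interval. If $b-a=2$, then its middle vector $v_m=\bv_m/t_m$ lies in the convex hull of $\pm v_a,\pm v_b$, where $v_a$ and $v_b$ are independent. This forces $|e_m|\geq2$, contrary to assumption. If $b-a>2$, choose $m$ so that $v_m$ is not an interior point of the hull. Then $t_m=1$ and $\bv_m$ lies on the boundary. Step 2 produces a shorter interval of the same kind, a contradiction.
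\end{proof}

\section{Proof of the Main Theorems}\label{sec6}

\subsection{The formula and uniqueness}
Let $M$ be a toric instanton with rod vectors $v$ and rod lengths $\ell$. By Theorem \ref{principle} and Lemma \ref{unique}, its metric is the determinant metric of a maximizer of $F_\ell$. This proves Theorem \ref{explicit}. Since $M$ is smooth, the maximizer satisfies $t_m=1$ for all $m$.

If $d=0$ the metric is Gibbons--Hawking. By reflection, the same is true if $d^*=0$. To prove Theorem \ref{main} we may therefore assume that $d\geq1$ and $d^*\geq1$.

Let $M'$ be a second instanton with the same model and rod vectors, and with lengths $\ell'$. Denote the two maximizers by $\mathfrak f,\mathfrak f'\in\cA(v)$. Both have all $t_m=1$, so the values of \eqref{F} at these frames do not depend on the lengths. Hence
\[
F_{\ell'}(\mathfrak f)=F_\ell(\mathfrak f)\geq F_\ell(\mathfrak f')=F_{\ell'}(\mathfrak f').
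\]
Thus $\mathfrak f$ also maximizes $F_{\ell'}$, and it is stationary for both $Z$ and $Z'$. By Lemma \ref{krylov}, its space $L$ consists of the vectors $Q(Z)u$ with $\deg Q<d$. Furthermore $Q(Z)u\neq0$ for every nonzero $Q$ of degree less than $n$.

Suppose that $c>0$. Then $\eta=\lambda/c$ is the same for $Z$ and $Z'$, so $(Z'-Z)L\subset L$. In particular $Z'-Z=Q(Z)$ with $\deg Q<d$. If $j=\deg Q\geq1$, then $Q(Z)Z^{d-j}u\in L$, although the polynomial involved has degree $d<n$. This is impossible. Hence $Z'-Z$ is a constant, and $\ell'=\ell$.

Suppose that $c=0$. Then $Z'L\subset L\oplus\R y$, so $Z'=Q(Z)$ with $\deg Q\leq d$. If $j=\deg Q\geq2$, then $Q(Z)Z^{d+1-j}u\in L\oplus\R y$, although the polynomial involved has degree $d+1<n$. Again this is impossible. Hence $Z'$ is an affine function of $Z$, and $\ell'=\ell$ after $M'$ is rescaled.

In both cases Lemma \ref{unique} shows that $M$ and $M'$ are equivariantly isometric. \qed

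\subsection{Proof of Theorem \ref{classical}}
Here $d\geq1$, $d^*\geq1$, and $v_m=\bv_m$. Lemma \ref{appendix} gives $e_m<2$, and the same lemma applied after reflection gives $-e_m<2$. Let $\Delta_I$ be the Vandermonde determinant of the nuts indexed by a set $I$, and let $s_k$ be the diagonal entries of $S_m$. The Cauchy--Binet formula gives
\[
Hv_m^1=\sum_{|I|=d}\Delta_I^2\prod_{k\in I}s_ka_k,\qquad H=\sum_{|I|=d}\Delta_I^2\prod_{k\in I}a_k .
\]
For $0<m<n$ both signs occur in the first sum, since $0<d<n$. Hence $|v_m^1|<1$, which proves (1).

If $M$ is spin, then each $e_m$ is even and therefore zero. In particular $v_2=-v_0$, so $|v_2^1|=1$, and (1) forces $n=2$. Then $N=0$ and $|v_1^1|<1$. The Kerr metrics realize all such data, since the ratio of angular velocity to surface gravity takes every value in $(-1,1)$. Thus (2) follows from Theorem \ref{main}.

Under the hypothesis of (3), $\Lambda$ has a basis consisting of $(1,N)$ and a vertical vector. The numbers $v_m^1$ are then integers, so by (1) every bounded rod has a vertical rod vector. Hence $n=2$ and $e_1\in\{0,\pm1\}$. These data are realized, for any length of the circle at infinity, by Schwarzschild and by the two orientations of Taub-bolt. Theorem \ref{main} gives (3).

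Finally let $c=0$, and let $D$ be the covolume of $\Lambda$. The fundamental group of the end has order $2/D$, and $\chi(M)=n$. Apply the Cauchy--Binet formula to the determinant in \eqref{Dm}. Removing the absolute values turns this determinant into $H\pi_d(z_m)$. It follows that $D\geq2a_m\pi_d(z_m)^2=2y_m^2$. The inequality is strict for $m=2$, where terms of both signs occur because $1\leq d\leq n-2$. Summing over $m$ gives $nD>2|y|^2=2$, which is (4). \qed

\subsection{Proof of Theorem \ref{existence}}
We first find a frame in $\cA(v)$ with all $t_m>1$. Let $\omega_m=v_m^2/v_m^1$. By \eqref{rod}, $\omega_k<\omega_{k-1}$ for exactly those $d$ indices $k$ at which $v^1$ changes sign. Take the corresponding coordinate vectors as the columns of $E$, and let the corresponding entries of $\lambda$ be $((\omega_{k-1}-\omega_k)/2)^{1/2}$. Set $y_k=0$ for these indices, and $y_k=((\omega_k-\omega_{k-1})/2)^{1/2}$ for the others. Then $\bv_m=v_m/|v_m^1|$, as desired. Consequently
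\[
\cF(\ell)\geq\delta\sum\ell_m-C\qquad\text{for some }\delta>0.
\]

For $0<\epsilon\leq1$, the function $\cF-\epsilon\sum\log\ell_m$ thus has a minimum in the open orthant, and the minimum points are uniformly bounded. At such a point $\log t_m=\epsilon/\ell_m$. Let $\epsilon\to0$, keeping $z_1=0$. By Lemma \ref{compact}, a subsequence of the maximizing frames converges to a frame satisfying the hypotheses of Proposition \ref{collision}. The limiting nuts are therefore distinct, and all $t_m=1$. Lemma \ref{krylov} and Proposition \ref{detprop} now give a smooth complete metric with the required model. The manifold is simply connected because the rod vectors generate $\Lambda$.

For the last assertion take $N=0$. Let $\Lambda$ be spanned by $\mathbf e=(1,0)$ and $\mathbf f=(\beta,1)$, where $0<\beta<1$ and $\beta\neq\frac12$. Consider, with signs adjusted according to \eqref{rod}, any sequence
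\[
\mathbf e,\ \mathbf f,\ \mathbf f-\mathbf e,\ \dots,\ \mathbf f,\ \mathbf f-\mathbf e,\ \mathbf e,
\]
whose interior terms belong to $\{\mathbf f,\ \mathbf f-\mathbf e,\ 2\mathbf f-\mathbf e\}$ and in which consecutive terms differ. Then $|e_m|\leq1$ and $0<|v_m^1|<1$. Any two terms are parallel or form a basis of $\Lambda$, except for the pair $\mathbf e$, $2\mathbf f-\mathbf e$. In every case the convex hull has no nonzero lattice point in its interior. Hence each of these sequences is realized by an instanton.

Now let the sequence run cyclically through the three interior vectors $k$ times. Apart from a bounded number of indices, the $e_m$ are then all equal to $1$ or all equal to $-1$. The intersection form is tridiagonal, with off-diagonal entries $\pm1$ and with diagonal entries $e_m$ up to a global sign. A matrix of this type with size $p$ and constant diagonal $\pm1$ has eigenvalues $\pm1+2\cos\frac{j\pi}{p+1}$. Since $p=3k+O(1)$, the signature is $\pm k+O(1)$. \qed

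\section{Analysis of the Determinant Metrics}\label{sec7}

We now prove Proposition \ref{detprop}. For a polynomial $Q(x)$, let $Q_j$ denote its coefficients and $\bar Q$ the polynomial with conjugate coefficients. Derivatives $\pa,\bar\pa$ act on the coefficients. The function $U_k=e^{i\theta_k}=(w-z_k)/r_k$ satisfies $\pa U_k=1/2r_k$ and $\bar\pa U_k=-U_k^2/2r_k$. Set $Y=2\pa\sigma$ and $\tilde Y=2\bar\pa\sigma$. Then
\begin{equation}\label{Y}
Y(Q)=\sum_k\frac{a_k}{r_k}Q(z_k)+cQ_{2d},\qquad \sigma-\bar\sigma=2i\rho Y,\qquad \pa\bar\pa\sigma=\frac{\pa\sigma+\bar\pa\sigma}{4i\rho},
\end{equation}
and for $\deg Q<2d$,
\begin{equation}\label{shift}
Y\big((w-x)Q\big)=\sigma(Q)=-\tilde Y\big((\bar w-x)Q\big).
\end{equation}
The Hermitian form $Y(\bar QQ')$ is positive definite on polynomials of degree at most $d$. Hence $H_d\neq0$ for $\rho>0$, and there is a unique monic polynomial $P$ of degree $d$ with $\sigma(Pl)=0$ whenever $\deg l<d$. We have $h=\sigma(P^2)=\sigma(P\bar P)$, so that
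\[
\im h=\rho\mathcal Y\quad\text{with }\mathcal Y=Y(P\bar P)>0,\qquad 2\pa h=Y(P^2),\qquad 2\bar\pa h=\tilde Y(P^2).
\]
By \eqref{shift}, for $\deg Q\leq d$,
\begin{equation}\label{reproduce}
Y(PQ)=Q(w)Y(P),\qquad Y(\bar PQ)=Q(\bar w)Y(\bar P),\qquad \tilde Y(PQ)=Q(\bar w)\tilde Y(P).
\end{equation}
In particular, $p:=2\pa h/\mathcal Y=P(w)/\bar P(w)$.

\subsection{The Einstein equations}
Differentiating $\sigma(Pl)=0$ gives $\sigma(l\,\pa P)=-\frac12Y(Pl)$. Take $l=\bar P-P$. The right side is $-\frac12(1-p)\mathcal Y$. The left side is
\[
(\sigma-\bar\sigma)(\bar P\,\pa P)=2i\rho\,(\pa P)(\bar w)\,Y(\bar P).
\]
Since $\mathcal Y=P(\bar w)Y(\bar P)$, we find $(\pa P)(\bar w)=-(1-p)P(\bar w)/4i\rho$. Therefore
\[
\pa\bar\pa h=(\pa\bar\pa\sigma)(P^2)+\tilde Y(P\,\pa P)=\frac{\pa h+\bar\pa h}{4i\rho}-\frac{(1-p)\bar\pa h}{2i\rho}=-\frac{\pa_\rho h}{4\rho}+\frac{2\,\pa h\,\bar\pa h}{h-\bar h}.
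\]
This is the first equation in \eqref{einstein}.

For the second equation, let $\tau_+$ be the determinant of $Y$ on polynomials of degree at most $d$, in the monomial basis. Let $\tau_-$ be the Gram determinant, with respect to $Y$, of the polynomials $(\bar w-x)x^j$ with $j<d$. By \eqref{shift},
\begin{equation}\label{tauminus}
\tau_-=\det\Big(\sum_ka_kr_kz_k^{i+j}+c\,\delta_{i+j,2d-2}\Big)=\det\big(\sigma((\bar w-x)x^{i+j})\big)=H_dP(\bar w).
\end{equation}
These polynomials are $Y$-orthogonal to $P$, and together with $P$ they form a basis of determinant $\pm P(\bar w)$. Hence $\tau_+|P(\bar w)|^2=\tau_-\mathcal Y$, and
\[
H^2\tau=|H_d|^2\mathcal Y=\tau_-\tau_+.
\]
Compute $\pa\log\tau_+=\operatorname{tr}(Y^{-1}\pa Y)$ in this basis. Since $r_k^2\,\pa(1/r_k)=-\pa r_k$, the block of size $d$ contributes $-\pa\log\tau_-$. Thus $\pa\log\tau=(\pa Y)(\bar PP)/\mathcal Y$. By \eqref{Y} we have $\pa Y=i(Y+\overline{\tilde Y})/4\rho$, and \eqref{reproduce} gives $\overline{\tilde Y}(\bar PP)=2p\,\pa\bar h$. Therefore
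\[
\pa\log\tau=\frac i{4\rho}+\frac{ip\,\pa\bar h}{2\rho\mathcal Y}=\frac{i}{4\rho}+i\rho\,\frac{\pa h\,\pa\bar h}{(\im h)^2}.
\]
This proves (1).

\subsection{The axis and the nuts}
On $\{z_{m-1}<z<z_{m+1}\}$ write $w-z_m=\frac12\xi^2$ with $\xi=s_1+is_2$. Then $\rho=s_1s_2$ and $U_m=\xi/\bar\xi$. Let $\cE$ denote any real analytic function of $(s_1^2,s_2^2)$ with values in $\R$ or $\R^2$. For $k\neq m$ we have $U_k=\pm1+i\rho\,\cE+\rho^2\cE$. Since $\bv$ is affine in $U_m$, it follows that
\[
\bar\xi\,\bv=s_1\mathbf b-is_2\mathbf a,\qquad \mathbf a=\bv_{m-1}+s_1^2\cE,\qquad \mathbf b=\bv_m+s_2^2\cE .
\]
Hence $\mathcal T:=|\xi|^2\tau=\det(\mathbf a,\mathbf b)$. On the other hand $\mathcal T=2r_m\tau_-\tau_+/H^2$. This is positive away from the nut, and $r_m\tau_+\to a_m\tau_-$ at the nut. The matrix in \eqref{tauminus} remains positive definite there. This proves \eqref{Dm}, and shows that $\mathcal T>0$ throughout the region.

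Introduce angles by $\phi=\varphi_1\bv_{m-1}+\varphi_2\bv_m$. Then
\begin{align*}
g&=\mathcal T(ds_1^2+ds_2^2)+\mathcal T^{-1}\big(s_1^2\det(d\phi,\mathbf b)^2+s_2^2\det(\mathbf a,d\phi)^2\big)\\
&=\mathcal T\sum_{j=1}^2\big(ds_j^2+s_j^2d\varphi_j^2\big)+\sum_{i,j=1}^2\cE\,(s_i^2d\varphi_i)(s_j^2d\varphi_j).
\end{align*}
This is a smooth metric in the Cartesian coordinates $s_je^{i\varphi_j}$, and (2) follows.

\subsection{Infinity}
Now let $\cE$ denote real analytic functions of $(1/r,\cos\theta)$. Each $U_k$ has the form $\cE+i\cE\sin\theta$. It equals $e^{i\theta}$ at $1/r=0$, and it equals $\pm1$ on the axis. The Schur complement of $A(e^{i\theta}I)$ in $M(e^{i\theta}I)$ is $|y|^2e^{i\theta}-|\lambda|^2e^{-i\theta}$. Thus \eqref{matrix} gives
\[
\re h=N\cos\theta+\frac{\sin^2\theta}{r}\cE,\qquad \im h=\rho V\Big(1+\frac{\cE}r\Big),\qquad |\bv^1|^2=1+\frac{\sin^2\theta}r\cE .
\]
These expansions imply (H2). With $\tilde V=\rho^{-1}\im h$, the metric is
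\[
g=\tilde V\big(|\bv^1|^2|dw|^2+\rho^2(d\phi^1)^2\big)+\tilde V^{-1}(d\phi^2-\re h\,d\phi^1)^2 .
\]
The tensors $\sin^2\theta\,|dw|^2$ and $\sin^2\theta\,d\phi^1$ are smooth across the axis. Comparing with \eqref{model}, we find $|g-g_{c,N}|+R|\nabla(g-g_{c,N})|=O(1/r)$. This proves (3). \qed

\appendix

\section{A Computation on a Bounded Rod}

\begin{lem}\label{appendix}
For a determinant metric with $d\geq1$ and for $0<m<n$,
\[
\det(\bv_{m-1},\bv_{m+1})<\det(\bv_{m-1},\bv_m)+\det(\bv_m,\bv_{m+1}).
\]
\end{lem}

\begin{proof}
On $\Gamma_m$ the functional $\sigma$ is real and constant, with matrix $M=M_m$ and leading block $A$. Let $X(s)=(l_1(s),\dots,l_d(s),\pi_d(s))$, and set
\[
\mathbf k(s)=\big(X(s)^T(\adj A)X(s),\ X(s)^T(\adj M)X(s)\big),\qquad \psi(s)=\psi_m\cdot X(s).
\]
Then
\[
\bv_{m+1}=\bv_m+2a_{m+1}\mathbf k(z_{m+1}),\qquad \bv_{m-1}=\bv_m-2a_m\mathbf k(z_m).
\]
The difference between the right and left sides of the asserted inequality is therefore $4a_ma_{m+1}\det(\mathbf k(z_m),\mathbf k(z_{m+1}))$.

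For $s\in[z_m,z_{m+1}]$, the form $\sigma((s-x)ll')$ on polynomials of degree less than $d$ is positive definite, by \eqref{tauminus}. Its determinant in the basis $l_j$ is $\psi(s)$, so $\psi(s)>0$. By \eqref{alg} we have $\det(\bv_m,\mathbf k)=\psi^2$. Thus $\mathbf k/\psi^2$ moves along a line which misses the origin, and it suffices to show that $\det(\mathbf k,\mathbf k')>0$.

Let $u$ be the polynomial of degree less than $d$ which represents evaluation at $s$ with respect to this positive form. Then $u(s)>0$. We claim that
\begin{equation}\label{wronskian}
\det(\mathbf k,\mathbf k')=2\psi(s)^2u(s).
\end{equation}
Both sides depend continuously on the moments, so we may assume that $\det A\neq0$. Let $K(s,x)=X(s)^TA^{-1}X(x)$, and let $P=\psi/\det A$ be the monic orthogonal polynomial. Write $K_0(s)=K(s,s)$. Then $\mathbf k=K_0\bv_m+(0,P^2\det A)$, and hence
\[
\det(\mathbf k,\mathbf k')=(\det A)^2\big(2K_0PP'-K_0'P^2\big).
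\]
The polynomial $(s-x)u(x)-K(s,x)$ has degree at most $d$ and is $\sigma$-orthogonal to all polynomials of lower degree. Therefore
\[
(s-x)u(x)=K(s,x)-\frac{K_0(s)}{P(s)}P(x).
\]
Differentiating in $x$ at $x=s$ gives $u(s)=K_0P'/P-\frac12K_0'$, and \eqref{wronskian} follows.
\end{proof}

\end{document}
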